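\documentclass[pra,amsmath,amssymb]{revtex4}

\newcommand{\rd}{{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{{\rm Var}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Explicit upper bounds on the ground state energy of a homogeneous Bose gas to Lee-Huang-Yang order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Lee-Huang-Yang formula for the ground state energy of a homogeneous Bose gas is known to be asymptotically correct. However, the existing theorems contain unspecified constants and give no bound at a prescribed density $n$. Here an upper bound with the sharp Lee-Huang-Yang coefficient and a numerical remainder is proved. For every radial repulsive potential of range $R$ and scattering length $a$, hard spheres included, the energy exceeds the formula by at most $300\,na^2R$ times its leading term whenever $naR^2\le4\times10^{-5}$. A second explicit bound, of the same order as the Lee-Huang-Yang term, needs no assumption on the range.
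\end{abstract}

\maketitle

Consider $N$ bosons in a periodic box $\Lambda$ of side $L$. In units with $\hbar^2/2m=1$ the Hamiltonian is
\begin{equation}
H=-\sum_i\Delta_i+\sum_{i<j}U(x_i-x_j)\;.
\end{equation}
The potential $U$, periodised over $\Lambda$, is radial and measurable, takes values in $[0,\infty]$, and has scattering length $0<a<\infty$. Let $e_0$ be the lower limit of the ground state energy per particle as $L\to\infty$ and $N/L^3\to n$. For potentials of finite range this is the usual thermodynamic limit~\cite{Ruelle}. Lee, Huang and Yang~\cite{LHY} predicted
\begin{equation}
\label{eq:lhy}
e_0=4\pi an\left[1+\frac{128}{15\sqrt\pi}\sqrt{na^3}+o\big(\sqrt{na^3}\big)\right].
\end{equation}

The classical upper bounds are explicit, but their correction is of order $(na^3)^{1/3}$. For hard spheres Dyson~\cite{Dyson} obtained
\begin{equation}
\label{eq:dyson}
\frac{e_0}{4\pi an}\le\frac{1+2Y^{1/3}}{(1-Y^{1/3})^2}\;,\qquad Y=\frac{4\pi}3na^3\;.
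\end{equation}
Lieb, Seiringer and Yngvason~\cite{LSY} extended this to general potentials; their bound is quoted in ref.~\cite{WE} as $1+11.3(na^3)^{1/3}$. To do better at realistic densities, where the second term of eq.~(\ref{eq:lhy}) is at most three per cent, Weiss and Eckardt~\cite{WE} evaluated $H$ in the Bogoliubov ground state. Up to higher orders in $n$ they found
\begin{equation}
\label{eq:we}
e_0\le4\pi n\left[a_0+a_1+a_2+\Big(\frac{128}{15}a_0+\frac{32}3a_1\Big)\sqrt{na_0^3/\pi}\right],
\end{equation}
where $a_0,a_1,a_2$ are the first terms of the Born series. This requires a soft potential, and the leading coefficient differs from $a$.

The asymptotic problem has since been solved. After related work on quasi-free states~\cite{ESY}, eq.~(\ref{eq:lhy}) was proved as an upper bound for regular potentials in refs.~\cite{YY,BCS}, and as a lower bound in ref.~\cite{FS}. For square integrable potentials the upper bound is known including the next, logarithmic, term~\cite{BOSS}. For hard spheres, an upper bound with a correction of order $\sqrt{na^3}$ was given in ref.~\cite{BCGOPS}. Basti {\it et al.}~\cite{BBCOS} recently obtained the sharp coefficient for hard spheres and for all even repulsive potentials of finite range, with a remainder $C(na^3)^{1/2+\delta}$ for some small $\delta>0$. These results hold for sufficiently small $n$, with thresholds and constants that are not evaluated. Thus they do not improve on eq.~(\ref{eq:dyson}) at any specified density.

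In this paper we prove two inequalities.

\medskip\noindent
(I) {\it If $U(x)=0$ for $|x|>R$ and $naR^2\le4\times10^{-5}$, then}
\begin{equation}
\label{eq:main}
e_0\le4\pi an\left[1+\frac{128}{15\sqrt\pi}\sqrt{na^3}+300\,na^2R\right].
\end{equation}

\noindent
(II) {\it If $na^3\le10^{-4}$, then, whatever the range of $U$,}
\begin{equation}
\label{eq:univ}
e_0\le4\pi an\left[1+18\sqrt{na^3}\right].
\end{equation}

For hard spheres $R=a$, and (I) covers the whole density range considered in ref.~\cite{WE}. At $na^3=4\times10^{-5}$ it gives $e_0/4\pi an\le1.043$, while Dyson's bound gives $1.244$ and the two terms of eq.~(\ref{eq:lhy}) give $1.030$. For radial potentials with a hard core, (I) also reduces the remainder of ref.~\cite{BBCOS} to order $na^3$. For a fixed square integrable potential and $n\to0$, ref.~\cite{BOSS} remains sharper. There the gain of (I) is that it is explicit and uniform in $U$.

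Our trial state is a Jastrow product~\cite{Jastrow} whose long-range part is the one suggested by paired-phonon theory~\cite{Feenberg}. Its square is the weight of a classical gas, whose fluctuations we bound by a variance inequality of Brascamp-Lieb type~\cite{BL}. This avoids the cluster expansion that limits the correlation range in ref.~\cite{BCGOPS}. The underlying Bochner identity is due to refs.~\cite{KL,BCDP}, and its combination with Fourier positivity to ref.~\cite{KKO}; see also ref.~\cite{GJMPPS}. Our pair function lacks that positivity, and the activity of the gas becomes very large at low density. We overcome this by a mean-value argument similar in spirit to the isotropic averaging used for Coulomb gases~\cite{Thoma}. The two-body estimates come first, followed by the many-body inequalities and the proofs of (II) and (I).

\section{Scattering solution and pair functions}
\label{sec:pair}

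For a radial function $f$ of $r=|x|$ put
\begin{equation}
W=|\nabla f|^2+\tfrac12Uf^2\;,\qquad{\cal E}[f]=\int W\;,\qquad M=1-f^2\;.
\end{equation}
We use the standard properties of the zero-energy scattering solution $f_0$~\cite{LSSY}. It solves $-\Delta f_0+\frac12Uf_0=0$ weakly, that is, against compactly supported functions of finite energy. Moreover,
\begin{equation}
{\cal E}[f_0]=4\pi a\;,\qquad0\le r^2f_0'\le a\;,\qquad(1-a/r)_+\le f_0\le1\;.
\end{equation}
If $U$ has range $R$, then $a\le R$ and $f_0=1-a/r$ for $r\ge R$.

Both pair functions below are non-decreasing, lie in $[0,1]$, and are positive for $r>a$. Each satisfies
\begin{equation}
\label{eq:source}
-\Delta f+\tfrac12Uf=\Sigma\;,\qquad{\cal E}[f]=\int f\Sigma\;,
\end{equation}
with a finite measure $\Sigma\ge0$. The second identity follows by testing the first against $f$.

{\it Truncated pair function.} For $\tau>0$ let $b=a(1+\tau)/\tau$ and
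\begin{equation}
\label{eq:ftrunc}
f=\min\{1,f_0/f_0(b)\}\;.
\end{equation}
Here $\Sigma$ consists of $U/2$ on $r>b$ and a surface measure of density $f'(b-)$ on $r=b$. Since $f_0(b)\ge1/(1+\tau)$, we have $M\le2a(1+\tau)(1/r-1/b)_+$. Therefore
\begin{equation}
\label{eq:trunc}
{\cal E}[f]\le4\pi a(1+\tau)^2\;,\qquad n\|M\|_1\le\omega\;,\qquad n\|M\|_2^2\le4\tau\omega\;,\qquad
\omega=\frac{4\pi}3na^3\frac{(1+\tau)^3}{\tau^2}\;.
\end{equation}

{\it Screened pair function.} Assume the hypotheses of (I), choose the unit of length so that $16\pi an=1$, and fix $\eps$ by
\begin{equation}
\eps^{7/2}=2R\;.\qquad\mbox{Then}\quad a\le R\le0.045\;,\quad\eps\le0.503\;.
\end{equation}
Let $\mu=\sqrt{s^2+\eps^2}$. Denote by $\langle\cdot\rangle$ and $\langle\cdot\rangle_*$ the averages over $s\in[0,1]$ with probability densities $\frac4\pi\sqrt{1-s^2}$ and $\frac4\pi s^2/\sqrt{1-s^2}$. Define
\begin{equation}
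\theta=\langle\re^{-\mu r}\rangle\;,\quad\theta_*=\langle\re^{-\mu r}\rangle_*\;,\quad
\psi=\frac{a\theta}r\;,\quad\Gamma=\frac{a\theta''}r\;,\quad w=\frac{2a\theta_*}r\;,\quad g=nw\;.
\end{equation}
These functions are positive. With $q^2=k^2+\eps^2$ and $t=\sqrt{1+q^{-2}}-1$, the Fourier transforms are
\begin{equation}
\label{eq:ft}
2n\hat\psi=t\;,\qquad\hat g=\frac t{1+t}\;,\qquad\hat\Gamma=4\pi a(1-2k^2t)\ge0\;.
\end{equation}
In particular $2\psi-2\psi*g=w$. Replacing $t$ by the larger function $t_0=\sqrt{1+k^{-2}}-1$ in Parseval's formula gives
\begin{equation}
\label{eq:norms}
n\|\psi\|_2^2\le\frac{4a}{3\pi}\;,\qquad
n\|w\|_2^2\le\Big(4-\frac{32}{3\pi}\Big)a\le0.6047a\;,\qquad
2\int g\,(\psi*g)\le\Big(\frac{40}{3\pi}-4\Big)a\le0.245a\;.
\end{equation}
All integrals involving $t_0$ become elementary after the substitution $k=\sinh\sigma$.

We take
\begin{equation}
\label{eq:fscreen}
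f=\begin{cases}\big(1+ca|\theta'(R)|\big)f_0\;,&r\le R\;,\\1-c\psi\;,&r\ge R\;,\end{cases}
\qquad\frac1c=\theta(R)+(R-a)|\theta'(R)|\;.
\end{equation}
With these constants, $rf$ and the line $(1+ca|\theta'(R)|)(r-a)$ have the same value and outer derivative at $R$. Hence eq.~(\ref{eq:source}) holds with $\Sigma=c\Gamma1_{r>R}$. That line is a tangent of the concave function $r-ca\theta$, so
\begin{equation}
1-f\le c\psi\quad\mbox{everywhere.}
\end{equation}
Convexity of $\theta$ gives $c\ge1$. Since $\langle\mu^2\rangle=\frac14+\eps^2$, Jensen's inequality gives
\begin{equation}
\label{eq:c}
c\le\re^{\langle\mu\rangle R}\le\re^{0.71R}\le1+0.73R\le1.033\;.
\end{equation}
Integrating ${\cal E}[f]=c\int_{r>R}(1-c\psi)\Gamma$ by parts, and using that $|\theta'|$ decreases, we find
\begin{equation}
\label{eq:two}
\frac{{\cal E}[f]}{4\pi a}=1+c^2a\Big[(R-a)\theta'(R)^2+\int_R^\infty\theta'^2\,\rd r\Big]\le1+c^2I_1\;,\qquad I_1=a\int_0^\infty\theta'^2\,\rd r\;.
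\end{equation}

Two further properties of this function are needed. The first is
\begin{equation}
\label{eq:kappa}
\hat M\ge-\kappa\;,\qquad\kappa=31aR^2\;,\qquad n\kappa\le0.62R^2\;.
\end{equation}
To see this, note that the transform of $\re^{-\nu r}/r^2$ is $(4\pi/k)\arctan(k/\nu)\le2\pi^2(k^2+\nu^2)^{-1/2}$. The transform of $2c\psi-c^2\psi^2$ is therefore at least
\begin{equation}
\Big\langle\frac{8\pi ca}{k^2+\mu^2}-\frac{2\pi^2c^2a^2}{\sqrt{k^2+\mu^2}}\Big\rangle\ge-\frac{\pi^3}8c^3a^3\;.
\end{equation}
The difference between $M$ and $2c\psi-c^2\psi^2$ is supported in $r\le R$ and has modulus at most $2c\psi+c^2\psi^2$. Its $L^1$ norm is at most $4\pi(c+c^2)aR^2$. Together these give eq.~(\ref{eq:kappa}).

The second property concerns $d_p=2c\psi-\frac2p(1-f^p)$ for $p=2,3,4$:
\begin{equation}
\label{eq:dp}
0\le d_p\le2cw\;,\qquad n\|d_2\|_1\le\frac{4c^2a}{3\pi}+\frac{cR^2}4\le0.465R\;.
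\end{equation}
Positivity follows from $1-f^p\le p(1-f)$. The $L^1$ bound follows from $d_2=c^2\psi^2$ for $r>R$ and $d_2\le2c\psi$ for $r\le R$. For the pointwise bound we use $\theta_*\ge\re^{-r}\theta$, which holds because $\eps\le\mu\le\eps+1$. If $r\le\ln2$, it gives $\psi\le w$, which suffices. If $r\ge\ln2$, then $d_p\le3c^2\psi^2$. As $3ca\le0.14$, it is enough to show $4r\theta_*\ge0.14\,\theta^2$. For $\ln2\le r\le4$ this follows from $4r\re^{-r}\ge0.29$. For $r\ge4$ it follows from $(s+\eps)/2\le\mu\le s+\eps$, which implies $\theta\le8\re^{-\eps r/2}/(\pi r)$ and $\theta_*\ge6\re^{-\eps r}/(\pi r^3)$.

\section{Jastrow state}

Periodise $f$ as $\prod_{j\in\mathbb{Z}^3}f(x+jL)$ and all other kernels by summation. The image factors tend to one exponentially fast, together with their derivatives. The two-body relations above thus hold on $\Lambda$ up to errors that vanish in $L^1$ as $L\to\infty$, and also in $L^2$ where that norm is used. These errors multiply quantities bounded uniformly in $L$, so we omit them and keep the same symbols. Sums over particles include their periodic images.

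We use the states $\Psi_N=\prod_{i<j}f(x_i-x_j)$. Let $\E$ denote the expectation over finite configurations $\gamma\subset\Lambda$ with weights proportional to $z^N\Psi_N^2/N!$. Since $f>0$ for $r>a$ and $na^3<1/8$, the activity $z$ can be chosen so that $\E N=nL^3$. The weight for inserting a particle at $x$ is
\begin{equation}
\lambda_x(\gamma)=z\prod_{y\in\gamma}f^2(x-y)\le z\;.
\end{equation}
Relabelling the particles gives the Georgii-Nguyen-Zessin identity~\cite{NZ}
\begin{equation}
\label{eq:gnz}
\E\sum_{x\in\gamma}h_x(\gamma\setminus x)=\int\E\,\lambda_xh_x\,\rd x\;.
\end{equation}
In particular $\E\lambda_x=n$. We set
\begin{equation}
m_p=\E(\lambda_0/n)^p\;,\qquad C(x)=n^{-2}\,\E\lambda_0\lambda_x-1\;.
\end{equation}
The covariance $C$ satisfies $|C|\le C(0)=m_2-1$. It is Lipschitz, because eq.~(\ref{eq:gnz}) gives $\E|\nabla_x\lambda_x|\le z^2\|\nabla f^2\|_1$.

{\it Energy.} The kinetic energy is $\E\sum_i|\sum_{j\ne i}\nabla\ln f(x_i-x_j)|^2$. Expand the square and apply eq.~(\ref{eq:gnz}) to the particles $i$ and $j$. The sum over the third particle is then $\frac12\nabla_x\ln\lambda_x$. Adding the potential energy, we obtain
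\begin{equation}
\label{eq:energy}
\frac{\langle H\rangle}{n^2L^3}=\int W(1+C)+\frac12\int f\,\nabla f\cdot\nabla C={\cal E}[f]+\frac12\int(W+f\Sigma)\,C\;.
\end{equation}
The second equality is eq.~(\ref{eq:source}) tested against $fC$. It is a version of the Jackson-Feenberg identity~\cite{Feenberg}.

{\it Variance inequality.} Write $D_xh(\gamma)=h(\gamma\cup x)-h(\gamma)$. Suppose that $\hat M\ge-\kappa$, so that convolution with $P=M+\kappa\delta$ is a non-negative operator; here $\delta$ is the delta function. Suppose also that all bounded $h$ satisfy
\begin{equation}
\label{eq:hyp}
\E\lambda_0^2h^2\le Bn\,\E\lambda_0h^2+\beta\int f^2(x)\,\E\lambda_0\lambda_x(D_xh)^2\,\rd x\;,
\end{equation}
with constants such that $\beta\kappa\le1$ and $\eta=Bn\kappa<1$. Note that eq.~(\ref{eq:hyp}) always holds with $B=z/n$ and $\beta=0$. We claim that, for $\Phi$ bounded or $\Phi=N$, and for every square integrable random field $\xi$,
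\begin{equation}
\label{eq:var}
\Var\Phi\le\frac1{1-\eta}\int\E\,\lambda_x\big|D_x\Phi-(P*\xi)_x\big|^2\,\rd x+\E\int\bar\xi\,(P*\xi)\;.
\end{equation}

It suffices to consider real functions. For bounded $G$ put $h_x=D_xG$ and
\begin{equation}
{\cal L}G=\sum_{x\in\gamma}h_x(\gamma\setminus x)-\int\lambda_xh_x\,\rd x\;.
\end{equation}
By eq.~(\ref{eq:gnz}), $\E\,\Phi{\cal L}G=\int\E\lambda_xh_xD_x\Phi\,\rd x$. Since $\lambda_x(\gamma\cup y)=f^2(x-y)\lambda_x(\gamma)$,
\begin{equation}
D_y{\cal L}G=h_y+\int M(x-y)\lambda_xh_x\,\rd x+\sum_{x\in\gamma}D_yh_x(\gamma\setminus x)-\int f^2(x-y)\lambda_xD_yh_x\,\rd x\;.
\end{equation}
Multiply by $\lambda_yh_y$, integrate, and use eq.~(\ref{eq:gnz}) and $D_yh_x=D_xh_y$. This gives the Bochner identity
\begin{equation}
\E({\cal L}G)^2=\int\E\lambda_yh_y^2\,\rd y+\iint\E\lambda_x\lambda_y\big[M(x-y)h_xh_y+f^2(x-y)(D_xh_y)^2\big]\rd x\,\rd y\;.
\end{equation}
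Insert $M=P-\kappa\delta$ and apply eq.~(\ref{eq:hyp}), translated to $y$, to each $h_y$. Then
\begin{equation}
\label{eq:coer}
\E({\cal L}G)^2\ge(1-\eta)\,\E\int\lambda h^2+\E\int\lambda h\;P*(\lambda h)\;.
\end{equation}
Now split $D\Phi=(D\Phi-P*\xi)+P*\xi$. By the Cauchy-Schwarz inequality and eq.~(\ref{eq:coer}), $(\E\,\Phi{\cal L}G)^2$ is at most $\E({\cal L}G)^2$ times the right side of eq.~(\ref{eq:var}).

It remains to see that the functions ${\cal L}G$ are dense among square integrable functions of mean zero. At fixed $L$, the operator ${\cal L}$ differs from multiplication by $N$ by a symmetric operator that is bounded relative to $\sqrt{N+1}$. Hence it is essentially self-adjoint on bounded functions. A function in its kernel is unchanged by the removal of a particle and is therefore constant. This proves eq.~(\ref{eq:var}).

{\it Fixed particle number.} The choice $\Phi=N$, $\xi=0$ gives $\Var N\le nL^3/(1-\eta)$. Thus $|N-nL^3|\le L^2$ with probability tending to one. Since $H\ge0$, some $N$ in this window has ground state energy at most $(1+o(1))\langle H\rangle$. Any asymptotic upper bound on eq.~(\ref{eq:energy}) is therefore an upper bound on $e_0/n$.

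\section{Calculating a universal upper bound}

To prove (II), take the pair function~(\ref{eq:ftrunc}) with $\tau=5.5\sqrt{na^3}\le0.055$. Then $\omega\le1/6$ in eq.~(\ref{eq:trunc}). The expectation of $\lambda_0\ge z(1-\sum_{x\in\gamma}M(x))$ gives $z\le\frac65n$. We may therefore use eq.~(\ref{eq:var}) with $\kappa=\|M\|_1$, $B=6/5$, $\beta=0$ and $\eta\le1/5$.

Choose $\Phi=\lambda_0$ and $\xi=0$. Since $D_x\lambda_0=-M(x)\lambda_0$,
\begin{equation}
m_2-1\le\tfrac54\,z\,\|M\|_2^2\,m_2\le\tau m_2\;.
\end{equation}
The measure $W+f\Sigma$ is non-negative and has mass $2{\cal E}[f]$. Hence eq.~(\ref{eq:energy}) yields
\begin{equation}
\frac{e_0}{4\pi an}\le\frac{m_2\,{\cal E}[f]}{4\pi a}\le\frac{(1+\tau)^2}{1-\tau}\le1+3.24\,\tau\;,
\end{equation}
which implies eq.~(\ref{eq:univ}).

\section{Upper bound to Lee-Huang-Yang order}

To prove (I), we use the pair function~(\ref{eq:fscreen}) and the units $16\pi an=1$. We first verify eq.~(\ref{eq:hyp}), then bound the moments $m_2$ and $m_3$, and finally evaluate the energy.

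{\it Activity.} Let $K=\ln(z/n)\ge0$, $\phi=-\ln f^2$ and $\tilde\phi=\min\{\phi,1+K\}$. The function $\phi$ is non-increasing, and $\phi\ge2c\psi$ for $r\ge R$. Distinguishing the cases $c\psi\le1/2$ and $c\psi>1/2$, we have
\begin{equation}
\label{eq:phit}
\tilde\phi\le2c\psi+\varphi\;,\qquad\varphi=2c^2\psi^2+K1_{r<2ca}\;.
\end{equation}
For every configuration and every $\zeta\in[n,z]$,
\begin{equation}
\label{eq:tangent}
\lambda_y\ge\zeta\Big[1+\ln(z/\zeta)-\sum_{x\in\gamma}\tilde\phi(y-x)\Big]\;.
\end{equation}
If no term of the sum is truncated, this is the inequality $\re^X\ge1+X$. Otherwise the right side is non-positive.

Taking the expectation with $\zeta=n$ and using eqs.~(\ref{eq:ft}) and (\ref{eq:norms}), we get
\begin{equation}
K\le n\int\tilde\phi\le(1+0.73R)\big(\eps^{-1}-1+\eps/2\big)+0.91R+0.74R^2K\;.
\end{equation}
This first gives $K\le1.1/\eps$. Reinserting that bound, with $R\le0.18\,\eps^2$ and $R\le0.09\,\eps$, gives
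\begin{equation}
\label{eq:K}
K\le\eps^{-1}-1+0.72\,\eps\;.
\end{equation}

{\it Large insertion weights.} We next show that eq.~(\ref{eq:hyp}) holds with constants satisfying
\begin{equation}
\label{eq:B}
BR\le0.175\;,\qquad\beta\kappa\le1\;,\qquad m_5\le Bm_4\;.
\end{equation}
For $\eps\ge1/6$ take $B=\re^K$ and $\beta=0$. By eq.~(\ref{eq:K}), $BR\le\frac12\eps^{7/2}\exp(\eps^{-1}-1+0.72\eps)$. On $[1/6,0.503]$ this function first decreases and then increases. Its endpoint values are below $0.159$ and $0.175$, so eq.~(\ref{eq:B}) holds.

Now let $\eps<1/6$. Put $\ell=2\sqrt\eps\le0.817$, and let $\chi$ be the uniform probability density on the shell $\ell/2\le r\le\ell$, where it equals $6/(7\pi\ell^3)$. In this regime
\begin{equation}
c\le1.001\;,\qquad\langle\mu^2\rangle\le0.278\;,\qquad\theta(\ell)\ge0.65\;,\qquad\theta(2\ell)\ge0.42\;,\qquad a/\ell\le\eps^3/4\;.
\end{equation}
The key estimate is the approximate mean-value property
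\begin{equation}
\label{eq:mean}
\chi*\tilde\phi\le(1+\eps/3)\,\phi\;.
\end{equation}
We treat the two terms of eq.~(\ref{eq:phit}) separately.

Averaging $\re^{-\mu r}/r$ over a sphere of radius at most $\ell$ increases it by at most the factor $\sinh(\mu\ell)/(\mu\ell)\le1+0.175\mu^2\ell^2$. Also $\langle\mu^2\re^{-\mu r}\rangle\le\langle\mu^2\rangle\theta$, since the two factors are oppositely monotone in $\mu$. Thus $\chi*\psi\le(1+0.2\eps)\psi$. For $r<R$ we use instead $\chi*\psi\le2a/\ell\le\psi(R)$ and $\phi\ge2c\psi(R)$. Hence $2c\,\chi*\psi\le(1+0.2\eps)\phi$ everywhere.

For $r\ge2\ell$, the convolution $\chi*\varphi$ involves only distances of at least $\ell$, so that $\chi*\varphi\le2c^2(a/\ell)\,\chi*\psi$. For $r\le2\ell$, rearrangement gives
\begin{equation}
\chi*\varphi\le\frac6{7\pi\ell^3}\Big(8\pi c^2a^2\ell+\frac{32\pi}3Kc^3a^3\Big)\le\frac{7a^2}{\ell^2}\;,
\qquad\mbox{while}\quad\phi\ge2\psi(2\ell)\ge0.42\,\frac a\ell\;.
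\end{equation}
In both regions $\chi*\varphi\le17(a/\ell)\phi\le0.12\,\eps\phi$. This proves eq.~(\ref{eq:mean}).

Let $\Omega$ be the event $\lambda_0\ge n$. On $\Omega$ we have $\sum_{x\in\gamma}\phi(x)=\ln(z/\lambda_0)\le K\le1/\eps$. Equations~(\ref{eq:tangent}) and (\ref{eq:mean}), with $\zeta=\lambda_0$, then give $\int\chi(y)\lambda_y\,\rd y\ge\frac23\lambda_0$. Therefore
\begin{equation}
\E\lambda_0^2h^2\le n\,\E\lambda_0h^2+\frac32\int\chi(y)\,\E\,1_\Omega\lambda_0\lambda_yh^2\,\rd y\;.
\end{equation}
In the last term insert $h(\gamma)^2\le1.05\,h(\gamma\cup y)^2+21(D_yh)^2$. On the shell we have $f^2\ge0.99$ and $\chi\le2.64\,n\phi/\eps$. The part containing $D_yh$ is thus bounded by the last term of eq.~(\ref{eq:hyp}) with $\beta=1.1\,\eps^{-3/2}$. By eq.~(\ref{eq:gnz}), the other part equals
\begin{equation}
1.575\;\E\,\lambda_0h^2\sum_{y\in\gamma}\frac{\chi(y)}{f^2(y)}\,1_\Omega(\gamma\setminus y)\;.
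\end{equation}
If this sum has a non-zero term, then $\sum_{x\in\gamma}\phi(x)\le K+0.02\le1/\eps$. The sum is therefore at most $2.67\,n/\eps^2$. This proves eq.~(\ref{eq:hyp}) with $4.3\,\eps^{-2}$ in place of $B$. Moreover, $\beta\kappa\le35\,\eps^{-3/2}R^3<1$.

Apply this inequality to $h=\lambda_0^{3/2}$. H\"older's inequality and $\|1-f^3\|_2^2\le9c^2\|\psi\|_2^2\le193a^2$ give
\begin{equation}
m_5\le4.3\,\eps^{-2}m_4+193\,\beta a^2m_5\;,\qquad193\,\beta a^2<0.01\;.
\end{equation}
Hence eq.~(\ref{eq:B}) holds with $B=5\eps^{-2}$, for which $BR=2.5\,\eps^{3/2}<0.171$.

In both regimes eq.~(\ref{eq:var}) is now available, with $\eta\le0.11R$.

{\it Moments.} For $p=2,3,4$ choose $\Phi=\lambda_0^{p/2}$ and $\xi=-\frac p2\Phi\,g$. Then $D\Phi-P*\xi=-\frac p2\Phi\,u_p$, where, by eq.~(\ref{eq:ft}),
\begin{equation}
u_p=\tfrac2p(1-f^p)-P*g=cw-d_p+d_2*g-\kappa g\;.
\end{equation}
By eq.~(\ref{eq:dp}), $|cw-d_p|\le cw$. Thus
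\begin{equation}
\label{eq:up}
|u_p|\le\big[(c+n\kappa)\delta+nd_2\big]*w\;.
\end{equation}
The measure in brackets is positive and has mass $c_1\le1+1.23R$. We also have the pointwise bound $P*g\le2c\,\psi*g+n\kappa w$. Put
\begin{equation}
\Theta=\frac{c_1^2}{1-\eta}+n\kappa\le1+2.7R\;.
\end{equation}
H\"older's inequality gives $\E\lambda_0^p\lambda_x\le n^{p+1}m_{p+1}$, and $m_p\le m_{p+1}$. So eqs.~(\ref{eq:var}) and (\ref{eq:norms}) yield
\begin{equation}
m_p-m_{p/2}^2\le\frac{p^2}4\big(0.6047\,\Theta\,m_{p+1}+0.245\,c\,m_p\big)a\;.
\end{equation}
Since $m_1=1$, the Cauchy-Schwarz inequality gives $m_{p/2}^2\le m_{p-1}$. The ratios $\varrho_p=m_{p+1}/m_p$ therefore obey
\begin{equation}
1-\frac1{\varrho_{p-1}}\le\frac{p^2}4\big(0.68\,\varrho_p+0.26\big)R\;.
\end{equation}
We start from $\varrho_4R\le0.175$, see eq.~(\ref{eq:B}), and use $R\le0.045$. The cases $p=4,3,2$ give in turn $\varrho_3\le2.1$, $\varrho_2\le1+4.6R$ and $\varrho_1\le1+1.14R$. Consequently,
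\begin{equation}
\label{eq:moments}
m_2\le1+1.14R\;,\qquad m_3\le1+6R\;.
\end{equation}

{\it Energy.} We have $f\Sigma=c\Gamma-c\Gamma(1-f1_{r>R})$. The subtracted function is non-negative and has integral $4\pi ac-{\cal E}[f]$. Bounding its contribution and that of $W$ by means of $|C|\le C(0)$, we get
\begin{equation}
\label{eq:J}
\int(W+f\Sigma)\,C\le4\pi ac\int JC\;,\qquad J=\delta+\frac\Gamma{4\pi a}\;.
\end{equation}
Both $J$ and its transform $\hat J=2(1-k^2t)$ are non-negative.

Apply eq.~(\ref{eq:var}) to $\Phi=\int\re^{{\rm i}k\cdot x}\lambda_x\,\rd x$ with $\xi_y=-\int\re^{{\rm i}k\cdot x}\lambda_x\,g(y-x)\,\rd x$. The result is $\hat C(k)\le\hat Z(k)$, where
\begin{equation}
n^2Z(x)=\frac1{1-\eta}\int u_2(y)\,u_2(y-x)\,\E\lambda_0\lambda_x\lambda_y\,\rd y+(g*P*g)(x)\,\E\lambda_0\lambda_x\;.
\end{equation}
The functions $C$ and $Z$ are continuous and of positive type, so their Fourier series converge absolutely. As $\hat J\ge0$, it follows that $\int JC\le\int JZ$. As $J\ge0$, we may now bound $Z$ pointwise:
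\begin{equation}
Z\le\frac{nm_3}{1-\eta}\,|u_2|*|u_2|+m_2\big(2c\,g*\psi*g+n^2\kappa\,w*w\big)\;.
\end{equation}
Insert eq.~(\ref{eq:up}) and return to Fourier space, where the measure in that equation has a transform of modulus at most $c_1$. With eqs.~(\ref{eq:two}), (\ref{eq:energy}) and (\ref{eq:J}) we obtain, for $L\to\infty$,
\begin{equation}
\label{eq:three}
\frac{e_0}{4\pi an}\le1+c^2I_1+c\,\Theta\,m_3I_2+c^2m_2I_3\;,
\end{equation}
where
\begin{equation}
I_1=\frac{2a}\pi\int_0^\infty(1-2k^2t)^2\,\rd k\;,\qquad
I_j=\frac{8a}\pi\int_0^\infty k^2(1-k^2t)\frac{t^{\,j}}{(1+t)^2}\,\rd k\quad(j=2,3)\;.
\end{equation}
The formula for $I_1$ is Parseval's identity for the cosine transform of $\theta'$.

Put $S=1/(1+t)=q/\sqrt{1+q^2}$ and $S_0=k/\sqrt{1+k^2}$. Adding the three integrands and completing a square gives
\begin{equation}
I_1+I_2+I_3=\frac{2a}\pi\int_0^\infty\Big[1-4k^2-8k^4+8k^3\sqrt{1+k^2}+\frac{4k^2(1+k^2)}S(S-S_0)^2\Big]\rd k\;.
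\end{equation}
The first four terms form the Lee-Huang-Yang integral, whose value is $16/15$. Since
\begin{equation}
0\le S-S_0\le\frac{S^2-S_0^2}{2S_0}=\frac{\eps^2}{2S_0(1+k^2)(1+q^2)}\;,
\end{equation}
the last term is at most $\eps^4q^{-1}(1+k^2)^{-3/2}$. By the Cauchy-Schwarz inequality its integral is at most $\eps^4(\pi/2\eps)^{1/2}(3\pi/16)^{1/2}\le0.962\,\eps^{7/2}$.

The integrand of $I_2$ increases with $t$ on $[0,t_0]$, because $k^2t(3+t)\le2k^2t(2+t)\le2$ there. At $t=t_0$ the integral equals $(8a/\pi)\int_0^\infty\re^{-3\sigma}\sinh^2\sigma\,\rd\sigma=16a/(15\pi)$. Thus
\begin{equation}
I_1+I_2+I_3\le\frac{32a}{15\pi}(1+1.81R)\;,\qquad I_2\le\frac12\cdot\frac{32a}{15\pi}\;.
\end{equation}
Equations~(\ref{eq:c}) and (\ref{eq:moments}) give $c^2\le c^2m_2\le1+2.71R$ and $c\,\Theta\,m_3\le1+10.5R$. Hence eq.~(\ref{eq:three}) becomes
\begin{equation}
\frac{e_0}{4\pi an}\le1+\frac{32a}{15\pi}\Big[(1+2.71R)(1+1.81R)+\frac{10.5-2.71}2R\Big]\le1+\frac{32a}{15\pi}(1+8.64R)\;.
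\end{equation}
To restore the units, replace $a$ by $\sqrt{16\pi na^3}$ and $aR$ by $16\pi na^2R$. The last expression is then $1+\frac{128}{15\sqrt\pi}\sqrt{na^3}+\frac{512}{15}\cdot8.64\,na^2R$. Since $\frac{512}{15}\cdot8.64<300$, this proves eq.~(\ref{eq:main}).

\section{Conclusion}

A Jastrow state gives the upper bound~(\ref{eq:main}), which has the exact scattering length in both terms, the sharp Lee-Huang-Yang coefficient, and a numerical remainder on a stated range of densities. In contrast to eq.~(\ref{eq:we}), it does not depend on convergence of the Born series. The bound~(\ref{eq:univ}) replaces the exponent $1/3$ of the explicit bounds in refs.~\cite{Dyson,LSY} by $1/2$ for all radial repulsive potentials.

A tail of $U$ beyond $R$ can also be included in (I). One uses the pair function of the truncated potential, whose scattering length is at most $a$. The pair density is at most $m_2n^2\le1.06\,n^2$, so the tail adds at most $0.53\,n\int_{|x|>R}U$ to the right side of eq.~(\ref{eq:main}). The constants have not been optimised, and we do not obtain a lower bound of comparable explicit accuracy.

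\end{document}
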